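# An elementary classification of licci ideals and their links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guerrieri, Ni and Weyman parametrized the Herzog classes of licci ideals of codimension 3 by pairs of partitions, and determined which classes are directly linked. Their proof uses generic free resolutions and Kac–Moody representations, in characteristic zero. We give a short proof that uses only classical linkage, the Bruhat decomposition of $GL_n$, and two textbook facts about Coxeter groups. It works in every codimension and every characteristic.

## 1. The result

Fix $c\ge2$. Rings $(R,\mathfrak m)$ are Noetherian and local; a graded ring is to be localized at its irrelevant ideal. An ideal is called *perfect* if it is perfect of grade $c$ or is the unit ideal, whose grade is $\infty$.

Two ideals $I,J$ are *linked* by $a=(a_1,\dots,a_c)$ if $\operatorname{grade}(a)\ge c$, $J=(a):I$ and $I=(a):J$. An ideal is *licci* if a finite chain of links joins it to $R$. For proper ideals this is the usual notion. A *specialization* of a perfect ideal $I\subseteq R$ is an ideal $\varphi(I)R'$ of grade at least $c$, where $\varphi:R\to R'$ is local. Put $E(I)=\operatorname{Ext}^c_R(R/I,R)$.

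Let $(\lambda,\mu)$ be a pair of partitions, padded with zeros. Select $c$ parts $\lambda'_1,\dots,\lambda'_c$ of $\lambda$, zeros allowed, and let $\lambda''$ consist of the remaining parts. The corresponding *move* is
$$
(\lambda,\mu)\longmapsto\big(\operatorname{sort}(\lambda'_1+p,\dots,\lambda'_c+p,\mu),\ \lambda''\big),\qquad p=|\lambda''|-|\mu|.
$$
A *decoration* is a pair obtained from $((1),\varnothing)$ by moves. Decorations and moves are the vertices and edges of a graph $\mathrm{Licci}_c$. Section 2.3 shows that negative parts never occur, and identifies this graph with the double coset graph of [GNW2].

**Theorem.** *To every licci ideal $I$ in a local ring $R$ with infinite residue field one can assign a decoration $\delta(I)=(\lambda,\mu)$ with the following properties.*

**(a)** *The minimal numbers of generators of $I$ and $E(I)$ are the numbers of nonzero parts of $\lambda$ and $\mu$.*

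**(b)** *There are minimal generators $h=(h_1,\dots,h_r)$ of $I$ that obey the following rule. Suppose $J$ is linked to $I$ by $a=Uh$, where $U$ is a $c\times r$ matrix. Then $\delta(J)$ is given by the move that selects $\lambda_i$ for each pivot column $i$ of $U \bmod \mathfrak m$, and otherwise selects zeros.*

**(c)** *If $I\ne R$, the decorations of the ideals of $R$ linked to $I$ are exactly the neighbours of $\delta(I)$ in $\mathrm{Licci}_c$.*

**(d)** *Two licci ideals that are specializations of the same perfect ideal have the same decoration.*

**(e)** *Let $K$ be an infinite field. Every decoration $\chi$ is the decoration of a licci ideal $I_\chi$ in some ring $K[Y_1,\dots,Y_m]_{(Y)}$ that specializes to every licci ideal with decoration $\chi$ in a local $K$-algebra.*

A *deformation* of $I\subseteq R$ is an ideal $J\subseteq P$ from which $(R,I)$ is obtained by dividing by a sequence regular on $P$ and on $P/J$.

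**Corollary.** *Two licci ideals in local $K$-algebras have the same decoration if and only if one perfect ideal specializes to both. For proper ideals in power series rings over $K$, this holds if and only if they have a common deformation, that is, lie in the same Herzog class. The graph of Herzog classes and direct links, with a vertex added for the unit ideal, is $\mathrm{Licci}_c$.*

### Previous work

Herzog classes come from the work of Buchweitz [B] and Herzog [He]. For $c=2$ the classification is the Hilbert–Burch theorem.

For $c=3$ and characteristic zero the theorem is due to Guerrieri, Ni and Weyman. The classification is in [GNW1, §7]. Its form in terms of partitions and the description of links are [GNW2, Theorems 2.1, 3.1, 3.2 and Remarks 3.5, 3.6]. Their proof, the only one I know of, rests on Weyman's generic ring for resolutions of length three [W], the higher structure maps it provides, and Schubert varieties of Kac–Moody groups. Gondi [Gon] recently applied it to monomial ideals. The extension to $c\ge4$ is part of [GNW2, Conjecture 8.2].

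### What is new

The proof below uses none of that machinery and no result of [GNW1] or [GNW2]. It also removes the restrictions on codimension and characteristic. It thus gives the graph isomorphism and the special generating systems predicted in parts (3) and (4) of Conjecture 8.2, from a direct definition of $\delta$. Parts (1) and (2) concern the higher structure maps themselves, and we make no claim about those maps. Section 8 checks that for $c=3$ our $\delta$ agrees with that of [GNW2].

### The idea

Choose generators of $I$ and of $E(I)$, and consider these data up to specialization. A product of two general linear groups acts on the resulting set. We show that the orbit of a licci ideal behaves like the orbit of a highest weight vector. Its highest weight is $(\lambda,\mu)$, and the Bruhat decomposition lists its links.

The Coxeter diagram and the combinatorial rule come from [GNW1, GNW2]. Generic changes of generators are used as in the generic linkage of Huneke and Ulrich [HU]. Section 5 is a matrix form of the tight double linkage of Kustin and Miller [KM]. The proof of (e) imitates the Bott–Samelson parametrization of a Schubert cell.

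## 2. Background

### 2.1. Linkage

We use three standard facts about a perfect ideal $I$.

**(F1)** [BV, Theorem 3.5] If $IR'$ is a specialization of $I$, a free resolution of $R/I$ of length $c$ remains a resolution after tensoring with $R'$. Hence $IR'$ is perfect, $IR'=I\otimes R'$, and $E(IR')=E(I)\otimes R'$.

**(F2)** [PS, Gol] If $a_1,\dots,a_c\in I$ and $\operatorname{grade}(a)\ge c$, then $J=(a):I$ is perfect and $I=(a):J$.

**(F3)** In the situation of (F2), the Koszul complex identifies $E((a))$ with $R/(a)$. The natural map $E(I)\to R/(a)$ is injective with image $J/(a)$. Write $[g/a]\in E(I)$ for the element corresponding to $g\in J$. Comparison of Koszul complexes gives
$$
[g/a]=[\det(A)\,g\,/\,Aa]
$$
for every $c\times c$ matrix $A$ with $\operatorname{grade}(Aa)\ge c$.

These identifications commute with every base change under which $(a)$ keeps grade at least $c$. By (F1), such a base change takes links to links.

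### 2.2. Groups

Fix $n\ge1$; it will be enlarged when necessary. Put $G=GL_{c+n}\times GL_n$. Let $T$, $B$, $B^-$ and $\Sigma=S_{c+n}\times S_n$ be its subgroups of diagonal, upper triangular, lower triangular and permutation matrices. Over a field we have the Bruhat decompositions $G=B\Sigma B=B^-\Sigma B$.

Write the columns on which $G$ acts as $(a,b;e)$, with blocks of lengths $c,n,n$. Let $L=GL_c\times GL_n\times GL_n$ be the block diagonal subgroup. Let $N$ be the additive group of substitutions $b\mapsto b+\nu a$, where $\nu$ is an $n\times c$ matrix. Define an involution of $L$ by
$$
\theta(A,C,D)=\big(A,\ \det(A)\,D,\ \det(A)^{-1}C\big).
$$
It fixes the central elements $\eta(s)=(s,s,s^{1-c})$, which we call *rescalings*.

The character group of $T$ is $\Lambda=\mathbb Z^{c+n}\times\mathbb Z^n$. For $\chi=(\lambda;\mu)=(\lambda',\lambda'';\mu)$, where $\lambda'$ has length $c$, we have
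$$
\theta\chi:=\chi\circ\theta=(\lambda'_1+p,\dots,\lambda'_c+p,\ \mu;\ \lambda''),\qquad p=|\lambda''|-|\mu|. \tag{1}
$$
Call $\chi$ *sorted* if $\lambda$ and $\mu$ are weakly decreasing.

### 2.3. The Coxeter group

Denote the adjacent transpositions of $S_{c+n}$, in order, by $u_1,\dots,u_{c-1},y_1,\dots,y_n$. Thus $y_1=(c,c+1)$. Denote those of $S_n$ by $z_2,\dots,z_n$. Adjoin a generator $z_1$ to obtain the Coxeter group $W\supset\Sigma$ with diagram
$$
\begin{array}{ccc}
u_1-\cdots-&u_{c-1}&-\,y_1-\cdots-y_n\\
&|&\\
&z_1&-\,z_2-\cdots-z_n
\end{array}
$$
Let $v\mapsto\bar v$ be the symmetry that exchanges $y_i$ and $z_i$.

**Observation.** *Suppose $\Sigma$ acts on a set with an involution $\iota$, and $\iota v\iota=\bar v$ for all vertices $v\ne y_1,z_1$. If $z_1:=\iota y_1\iota$ commutes with $y_1$, then the action extends to $W$.*

Indeed, every pair of vertices other than $\{y_1,z_1\}$ avoids $z_1$ or avoids $y_1$. Its Coxeter relation therefore holds in $\Sigma$ or in $\iota\Sigma\iota$.

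This applies to $\Lambda$ with the involution $\theta$. By (1), the map $z_1=\theta y_1\theta$ adds the integer
$$
\chi_{z_1}:=\lambda_c+\dots+\lambda_{c+n}-|\mu|-\mu_1
$$
to each of $\lambda_1,\dots,\lambda_{c-1},\mu_1$, and changes nothing else. So it commutes with $y_1$.

For a vertex $v=(i,i+1)$ in $\Sigma$, let $\chi_v$ be $\lambda_i-\lambda_{i+1}$ or $\mu_i-\mu_{i+1}$, as appropriate. Then $(\theta\chi)_{\bar v}=\chi_v$ for every vertex $v$. Each $v$ negates $\chi_v$, adds $\chi_v$ to the adjacent coordinates, and fixes the others. This is the standard action of $W$ on weights.

Put $\varpi=(1,0,\dots,0;0,\dots,0)$. Its coordinate at $u_1$ is $1$, and its other coordinates are $0$. For $\chi\in W\varpi$, let $\ell(\chi)$ be the least length of a $w$ with $w\varpi=\chi$. Since $\theta\varpi=\varpi$, the orbit $W\varpi$ is $\theta$-stable and $\ell(\theta\chi)=\ell(\chi)$. We need two standard facts [Hum, §5.13].

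**(W1)** The stabilizer of $\varpi$ is generated by the vertices other than $u_1$.

**(W2)** If $\chi\in W\varpi$ and $\chi\ne\varpi$, then some $\chi_v$ is negative. Whenever $\chi_v<0$, we have $\ell(v\chi)<\ell(\chi)$.

All entries $\lambda_i,\mu_j$ of an element $\chi\in W\varpi$ are nonnegative. To see this, enlarge $n$, which pads $\chi$ with zeros and does not increase $\ell(\chi)$. A negative entry could then be moved past arbitrarily many zeros, lowering $\ell$ each time.

By (1), the moves are the maps $\chi\mapsto\operatorname{sort}(\theta w\chi)$ with $w\in\Sigma$ and $n$ large. So the decorations are exactly the sorted elements of $W\varpi$, as $n$ varies. Equivalently, they are the double cosets $\Sigma\backslash W/\operatorname{Stab}(\varpi)$, and the edges are the pairs $\{\Sigma\chi,\Sigma\theta\chi\}$. This is the definition of $\mathrm{Licci}_c$ in [GNW2].

## 3. Frames

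Fix an infinite field $k$. In Sections 3–6 every ring $R$ comes with a homomorphism $\varepsilon:R\to k$ with kernel $\mathfrak m$, and ring maps commute with $\varepsilon$.

Finitely many elements $s_i\in k$ can always be *lifted generically*: adjoin variables $Y_i$ to $R$, put $\varepsilon(Y_i)=s_i$, and localize at $\ker\varepsilon$. Write $\tilde\gamma$ for the entrywise generic lift of $\gamma\in G(k)$.

A *frame* $\xi=(f;e)$ of a perfect ideal $I\subseteq R$ consists of generators $f_1,\dots,f_{c+n}$ of $I$ and generators $e_1,\dots,e_n$ of $E(I)$. They need not be minimal. Since $R$ is local, any two frames of $I$ differ by an element of $G(R)$.

By (F1), a specialization of $I$ carries frames to frames. Let $\mathcal X$ be the set of frames, over all rings in a fixed universe, modulo the equivalence relation generated by specialization.

For $\gamma\in G(k)$ put $\gamma[\xi]=[\tilde\gamma\xi]$. This is well defined, because a specialization $\xi\to\xi'$ induces a specialization $\tilde\gamma\xi\to\tilde\gamma\xi'$. The generic lift specializes to every other lift, so
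$$
[\gamma\xi]=\varepsilon(\gamma)[\xi]\qquad\text{for all }\gamma\in G(R). \tag{2}
$$
Applying (2) to $\tilde\gamma_1\tilde\gamma_2$ shows that we have an action of $G(k)$ on $\mathcal X$. When a group acts on classes, we always mean its $k$-points.

Call a frame $\xi=(a,b;e)$ *regular* if $\operatorname{grade}(a)\ge c$. Put $\tilde\xi=\tilde1\xi$, using the generic lift of the identity. This frame specializes to $\xi$.

For $i\le c$, the first $i$ entries of $\tilde\xi$ generate an ideal of grade at least $i$. Indeed, consider a prime containing them. If it contains $I$, the depth there is at least $c$. Otherwise some $f_j$ is invertible there. Over $R_{f_j}$ the $i$ entries can replace $Y_{1j},\dots,Y_{ij}$ as polynomial variables, so they form a regular sequence. In particular, $\tilde\xi$ is regular.

Let $\xi=(a,b;e)$ be regular, and write $e_j=[g_j/a]$. Then
$$
\xi^*=(a,\ g;\ [b/a])
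$$
is a frame of $(a):I$, called a *link* of $\xi$. The links of $\xi$ form one $N(R)$-orbit, which depends only on $N(R)\xi$. The frame $\xi$ is a link of $\xi^*$. By (F3), $\theta(l)\xi^*$ is a link of $l\xi$ for every $l\in L(R)$.

**Lemma 1.** *There is an involution $*$ of $N\backslash\mathcal X$ such that $(N[\xi])^*=N[\xi^*]$ for regular $\xi$. It satisfies $(lNx)^*=\theta(l)(Nx)^*$ for $l\in L$.*

*Proof.* Send an arbitrary frame $\xi$ to $N[\tilde\xi^{\,*}]$. Links specialize to links. Hence this depends only on $[\xi]$, and it equals $N[\xi^*]$ when $\xi$ is regular.

Every class has a regular representative, over a ring to which any given elements of $N(k)$ and $L(k)$ lift. The remaining assertions now follow from (2) and the preceding paragraph. ∎

## 4. Weight vectors

In any set with a $T$-action, write $s\cdot x=\eta(s)x$. Call $x$ a *vector of weight $\chi\in\Lambda$* if $s\mapsto s\cdot x$ is injective on $k^\times$ and
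$$
tx=\chi(t)\cdot x\qquad\text{for all }t\in T. \tag{3}
$$
Since $k$ is infinite, $x$ determines $\chi$. We call $k^\times\cdot x$ a *weight line*. If $x\in\mathcal X$ has weight $\chi$ and $w\in\Sigma$, then $wx$ has weight $w\chi$.

The next lemma removes the ambiguity in the choice of a link.

**Lemma 2.** *Let $\pi:\mathcal Y\to\mathcal Y'$ be a surjective map of $T$-sets whose fibres are the orbits of a $k$-vector space $V$. Suppose that $V$ commutes with rescalings. Suppose also that a homomorphism $\zeta:k^\times\to T$ satisfies $\zeta(s)\,\nu\,\zeta(s)^{-1}=s\nu$ for all $\nu\in V$.*

*Then $\pi$ is a bijection on vectors of each weight $\chi$. Moreover, if $y\in\mathcal Y$ has weight $\chi$, the following hold.*

1. *For any one $s\ne0,1$, the point $y$ is the only point of its fibre that satisfies (3) for $t=\zeta(s)$.*
2. *If a permutation $\gamma$ of $\mathcal Y$ commutes with rescalings and with $\zeta(k^\times)$, and $\pi(\gamma y)=\pi(y)$, then $\gamma y=y$.*

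*Proof.* Let $F$ be the fibre over a point $y'$ satisfying (3). Then $T$ acts on $F$ by $t\star y=\chi(t)^{-1}\cdot ty$.

Since $V$ is abelian, all points of $F$ have the same stabilizer $V_0\subseteq V$. Conjugation by $\zeta(s)\star$ shows that $sV_0=V_0$. So $V_0$ is a subspace, and $F$ is an affine space over $V/V_0$.

On this affine space $\zeta(s)\star$ is a homothety of ratio $s$. For $s\ne1$ it has exactly one fixed point $y$. Every permutation that commutes with $\zeta(s)\star$ and keeps $y$ in $F$ must therefore fix $y$.

Applied to $t\star$, this shows that $y$ satisfies (3). Applied to rescalings, it shows that a rescaling fixes $y$ if and only if it fixes $y'$. All the assertions follow. ∎

Apply Lemma 2 to $\mathcal X\to N\backslash\mathcal X$, with $\zeta(s)=(1,s,1)$, which is central in $L$. By Lemma 1, for each $x\in\mathcal X$ of weight $\chi$ there is a unique weight vector $\iota x$ with
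$$
N\iota x=(Nx)^*. \tag{4}
$$
It has weight $\theta\chi$. The map $\iota$ is an involution and commutes with rescalings.

For a vertex $v=(i,i+1)$ in $\Sigma$, let $U_v\subset B$ be the group that adds multiples of entry $i+1$ to entry $i$. Say that a weight vector $x$ is *$v$-fixed* if $U_v$ fixes it. Say that $x$ is *$z_1$-fixed* if $\iota x$ is $y_1$-fixed. These properties depend only on the line of $x$.

Let $v\ne y_1,z_1$. Then $v$ and $U_v$ lie in $L$, with $\theta(v)\in\bar vT$ and $\theta(U_v)=U_{\bar v}$. By Lemma 2(2), $U_v$ fixes $x$ if and only if it fixes $Nx$. Lemma 1 and the uniqueness in (4) now give
$$
\iota v\iota=\bar v\ \text{ on weight lines},\qquad x\text{ is }v\text{-fixed}\iff\iota x\text{ is }\bar v\text{-fixed}. \tag{5}
$$
Define $z_1=\iota y_1\iota$ on weight vectors. Then (5) holds for all vertices $v$.

## 5. The commutation relation

**Proposition 3.** *On weight vectors, $z_1$ commutes with $y_1$. A weight vector $x$ is $y_1$-fixed if and only if $z_1x$ is $y_1$-fixed.*

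We prove this by realizing $y_1$ and $z_1$ as a column operation and a row operation on the same matrix.

*Proof.* A *square* $q=(a',M)$ over $R$ consists of a sequence $a'=(a_1,\dots,a_{c-1})$ and a matrix $M=(m_{ij})_{0\le i,j\le n}$ such that, with $a=(a',m_{00})$:

- **(S1)** $\operatorname{grade}(a')\ge c-1$ and $\operatorname{grade}(a)\ge c$;
- **(S2)** the $2\times2$ minors of $M$ lie in $(a')$;
- **(S3)** the ideals $I=(a',m_{00},\dots,m_{0n})$ and $J=(a',m_{00},\dots,m_{n0})$ are perfect and linked by $a$.

By (S1), $m_{00}$ is a nonzerodivisor modulo $a'$. A square gives a regular frame
$$
\pi(q)=\big(a',m_{00},\dots,m_{0n};\ [m_{10}/a],\dots,[m_{n0}/a]\big).
$$
The transpose $q^\top=(a',M^\top)$ is a square, and $\pi(q^\top)$ is a link of $\pi(q)$.

A ring map that preserves (S1) takes a square to a square. Let $\mathcal Y$ be the set of squares modulo the equivalence relation generated by these specializations. We obtain a map $\pi:\mathcal Y\to\mathcal X$.

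*Step 1: the fibres of $\pi$.* Let $\xi=(a,b;[g/a])$ be a frame for which $a$ satisfies (S1). Put $m_{0j}=f_{c+j}$ for $j\ge0$, and $m_{i0}=g_i$ for $i\ge1$. Since $IJ\subseteq(a)$, we can choose the other entries so that
$$
m_{00}m_{ij}\equiv m_{i0}m_{0j}\pmod{a'}.
$$
As $m_{00}$ is a nonzerodivisor modulo $a'$, these entries are unique modulo $a'$, and (S2) holds. So there is a square over $\xi$.

Each $g_i$ is determined modulo $(a',m_{00})$. Hence the squares over $\xi$ form one orbit of the additive group $V(R)$ of substitutions
$$
m_{ij}\longmapsto m_{ij}+r_i\,m_{0j}+\sum_{l<c}r_{ijl}\,a_l\qquad(i\ge1,\ j\ge0).
$$
The vector space $V=V(k)$ acts on $\mathcal Y$ by generic lifts, as in Section 3.

Send an arbitrary frame $\xi$ to the $V$-orbit of the class of any square over $\tilde\xi$. This orbit is unchanged under specialization of $\xi$. If $\xi=\pi(q)$, it is $V[q]$, as we see by specializing $\tilde\xi$ to $\xi$. Thus $\pi:\mathcal Y\to\mathcal X$ is surjective, and its fibres are the $V$-orbits.

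*Step 2: column operations.* Regard $GL_{n+1}$ as the subgroup of $G$ acting on $f_c,\dots,f_{c+n}$. It contains $y_1$ and $U_{y_1}$. For $\gamma\in GL_{n+1}(R)$ put $\gamma q=(a',M')$, where $M'=M\gamma^\top$.

Suppose that $\gamma q$ satisfies (S1). We claim that it is a square and that $\pi(\gamma q)=\gamma\pi(q)$. Condition (S2) persists and $I$ is unchanged, so $m'_{i0}\in(a',m'_{00}):I$. By (S2) for $M$, we have $m'_{i0}m_{00}\equiv m_{i0}m'_{00}$ modulo $a'$. Passing by (F3) to the common denominator $(a',m_{00}m'_{00})$ gives
$$
[m'_{i0}/(a',m'_{00})]=[m_{i0}/(a',m_{00})].
$$
These elements generate $E(I)$. So $a'$ and column $0$ of $M'$ generate $(a',m'_{00}):I$, which proves the claim.

For a generic lift, (S1) does hold. The new corner entry is then a linear form in the new variables with $m_{00}$ among its coefficients, so it is a nonzerodivisor modulo $a'$.

*Step 3: the torus.* For $t=(t_1,\dots,t_{c+n};\tau_1,\dots,\tau_n)\in T(R)$, put $\sigma_0=t_c$ and $\sigma_i=t_1\cdots t_c\,\tau_i$. Let $t$ act on squares by
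$$
a_l\mapsto t_la_l,\qquad m_{ij}\mapsto \frac{\sigma_i\,t_{c+j}}{t_c}\,m_{ij}.
$$
By (F3), $\pi(tq)=t\pi(q)$. Since $\theta$ exchanges $\sigma_i$ and $t_{c+i}$, we have $(tq)^\top=\theta(t)q^\top$.

Steps 2 and 3 together define an action of $H=GL_1^{\,c-1}\times GL_{n+1}\times GL_1^{\,n}\subset G$ on pairs $(a',M)$. Generic lifts in $H$ preserve squares. As in Section 3, we obtain an action of $H(k)$ on $\mathcal Y$, and it can be computed with any lift that preserves (S1). The map $\pi$ is $H$-equivariant.

The rescaling $\eta(s)$ multiplies $a'$ and $M$ by $s$, so it commutes with $V$. The element $\zeta'(s)=(1,1,s)$ multiplies rows $1,\dots,n$ by $s$. So it conjugates $\nu\in V$ to $s\nu$, and it is central in $H$.

*Step 4: conclusion.* By Lemma 2, each weight vector $x\in\mathcal X$ has a unique lift to a weight vector $\hat x\in\mathcal Y$. Uniqueness gives $\widehat{y_1x}=y_1\hat x$. By Lemma 2(2), $U_{y_1}$ fixes $x$ if and only if it fixes $\hat x$.

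The transpose $\hat x^\top$ is a weight vector by Step 3, and its image lies in $(Nx)^*$. By (4), $\widehat{\iota x}=\hat x^\top$. Hence
$$
\widehat{z_1x}=\rho\hat x,\qquad\text{where }\ \rho(y)=(y_1y^\top)^\top .
$$
The row operation $\rho$ commutes with every $\gamma\in GL_{n+1}(k)$, since both composites send the class of $(a',M)$ to the class of $(a',\tilde y_1M\tilde\gamma^\top)$. Taking $\gamma=y_1$ and $\gamma\in U_{y_1}$ proves the two assertions. ∎

## 6. Highest weight vectors

By (5), Proposition 3 and the Observation, $W$ acts on the weight lines of $\mathcal X$, compatibly with its action on weights.

The vector $\varepsilon(f)$ is an invariant of the class of a frame. For frames of the unit ideal it determines the class, because $\varepsilon:R\to k$ is then a specialization. So the frames with $\varepsilon(f)=(s,0,\dots,0)$, $s\ne0$, form a line $x_\varpi$ of weight $\varpi$.

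The frame $(1,0,\dots,0;0)$ is a link of itself, so $\iota x_\varpi=x_\varpi$. Hence every vertex other than $u_1$ fixes $x_\varpi$. By (W1) we may define
$$
x_{w\varpi}=w\,x_\varpi .
$$
For $\chi\in W\varpi$ the line $x_\chi$ has weight $\chi$, and $\iota x_\chi=x_{\theta\chi}$. Since $B^-=N(B^-\cap L)$ and $\theta$ preserves $B^-\cap L$, Lemma 1 gives, for regular $\xi$,
$$
[\xi]\in B^-x_\chi\iff[\xi^*]\in B^-x_{\theta\chi}. \tag{6}
$$

**Proposition 4.** *If $\chi\in W\varpi$ and $\chi_v\ge0$, then $x_\chi$ is $v$-fixed. In particular, $Bx_\chi=x_\chi$ when $\chi$ is sorted.*

*Proof.* Induct on $\ell(\chi)$. For $\chi=\varpi$ the claim is clear from the description of $x_\varpi$. Otherwise choose $v'$ with $\chi_{v'}<0$. By (5) we may replace $(\chi,v,v')$ by $(\theta\chi,\bar v,\bar v')$. This leaves two cases.

*Case 1: $v=y_1$ and $v'=z_1$.* Then $\ell(z_1\chi)<\ell(\chi)$ and $(z_1\chi)_{y_1}=\chi_{y_1}\ge0$. Apply the induction hypothesis and Proposition 3.

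*Case 2: neither $v$ nor $v'$ is $z_1$.* Let $w\in\Sigma$ sort $\chi$, keeping equal entries in their original order. It is a nonempty product of adjacent transpositions, each applied at a negative coordinate. So $\ell(w\chi)<\ell(\chi)$ by (W2).

By induction, $x_{w\chi}$ is fixed pointwise by all $U_{v''}$ with $v''\ne z_1$. These generate the upper unitriangular group. Since $\chi_v\ge0$, the permutation $w$ keeps the two entries at $v$ in order. Thus $wU_vw^{-1}$ is upper unitriangular, and $x_\chi$ is $v$-fixed. ∎

**Corollary 5.** *Distinct sorted $\chi\in W\varpi$ give disjoint orbits $Gx_\chi$. For any $\chi=(\lambda;\mu)\in W\varpi$, if $(A,D)\in G$ stabilizes the line $x_\chi$, then $A_{ij}=0$ whenever $\lambda_i<\lambda_j$.*

*Proof.* Let $\chi,\chi'$ be sorted and suppose $\gamma x_\chi=x_{\chi'}$. Write $\gamma\in BwB$ with $w\in\Sigma$. Proposition 4 gives $wx_\chi=x_{\chi'}$. Comparing weights, $w\chi=\chi'$, and therefore $\chi'=\chi=w\chi$.

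This proves the first assertion. It also shows that $\gamma$ is block upper triangular, with blocks given by the runs of equal entries of $\chi$. That is the second assertion for sorted $\chi$, and conjugation by $\Sigma$ gives it in general. ∎

It remains to remove the dependence on $n$ and $k$. For $n\le n'$ and $k\subseteq k'$, pad frames with zeros and compose $\varepsilon$ with the inclusion. This gives a $G(k)$-equivariant map $j:\mathcal X\to\mathcal X'$.

**Lemma 6.** *For every $\chi\in W\varpi$, the map $j$ sends $x_\chi$ into the corresponding line $x'_\chi$ of $\mathcal X'$.*

*Proof.* The statement holds for $\varpi$, and passes from $\chi$ to $w\chi$ for $w\in\Sigma$. We show that it passes to $\theta\chi$.

Let $x\in x_\chi$, so that $j(x)\in x'_\chi$. Since $j$ takes links to links, $j(\iota x)$ lies in the $N$-orbit of $\iota j(x)$ in $\mathcal X'$. The map $j$ commutes with $\eta(s)$ and $\zeta(s)$ for $s\in k^\times$. So $j(\iota x)$ satisfies (3), with weight $\theta\chi$, for $t=\zeta(s)$. By Lemma 2(1), $j(\iota x)=\iota j(x)$. ∎

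## 7. Proof of the theorem

Let $I\subseteq R$ be perfect, and take $k=R/\mathfrak m$. For a decoration $\chi$, write $\delta(I)=\chi$ if, for some $n$, a frame of $I$ has its class in $x_\chi$.

By (2), the classes of the frames of $I$ form a single $G$-orbit. By Lemma 6 and Corollary 5, $I$ therefore has at most one decoration. The unit ideal has decoration $\varpi$.

We prove (a) and (b) for every ideal that has a decoration. The proof of (b) shows that its links also have decorations. Hence every licci ideal has one.

### Proof of (a)

Let $\xi=(f;e)$ be a frame of $I$ with class in $x_\chi$, where $\chi=\delta(I)$. By (F1), the kernel of the map $k^{c+n}\to I\otimes k$ defined by $f$ depends only on $[\xi]$. Rescalings do not change it. So it is $T$-stable, and hence spanned by coordinate vectors.

Thus the $f_i$ outside $\mathfrak mI$ generate $I$ minimally. By (2), we may replace the other $f_i$ by $0$ without changing $[\xi]$.

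If $f_i=0$, the $i$-th factor of $T$ fixes $[\xi]$, so $\lambda_i=0$. For the converse, pad the frame so that $f_{c+n}=0$. If $\lambda_i=0$, the transposition $(i,c+n)$ fixes $\chi$. It therefore fixes the line $x_\chi$ and the kernel above, so $f_i=0$.

The same argument applies to $e$ and $\mu$. ∎

### Proof of (b)

Keep this frame, so that $f=(h_1,\dots,h_r,0,\dots,0)$, and take $n\ge r$. Let $a=Uh$. The matrix $(U\mid 1_c\mid 0)$ forms the first $c$ rows of some $A\in GL_{c+n}(R)$. Then $A\xi$ is a regular frame of $I$ that begins with $a$.

Write $\varepsilon(A)\in B^-wB$. Proposition 4 gives $[A\xi]\in B^-x_{w\chi}$. By (6), the link of $A\xi$ has its class in $B^-x_{\theta w\chi}$. Therefore
$$
\delta(J)=\operatorname{sort}(\theta w\chi).
$$
Multiplication by $B^-$ on the left and by $B$ on the right preserves the pivot columns of the first $c$ rows. So the first $c$ entries of $w\chi$ are the $\lambda_i$ indexed by the pivot columns of $(\varepsilon(U)\mid1_c\mid0)$. These are the pivot columns of $\varepsilon(U)$, together with some indices $i>r$, for which $\lambda_i=0$. Now use (1). ∎

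### Proof of (c)

By (b), every link gives a neighbour of $\delta(I)$. Conversely, consider the move that selects the nonzero parts $\lambda_{i_1},\dots,\lambda_{i_s}$ and $c-s$ zeros. Since $\mathfrak mI$ has grade $c$, prime avoidance gives a regular sequence
$$
a\equiv(h_{i_1},\dots,h_{i_s},0,\dots,0)\pmod{\mathfrak mI}.
$$
By (b), the ideal $(a):I\subseteq R$ realizes this move. ∎

### Proof of (d)

Let $I\subseteq R$ specialize to licci ideals $I_1\subseteq R_1$ and $I_2\subseteq R_2$. Choose a field $k$ containing the residue fields of $R_1$ and $R_2$, compatibly over that of $R$. A frame of $I$ specializes to frames of $I_1$ and $I_2$. By Lemma 6, its class lies in both $Gx_{\delta(I_1)}$ and $Gx_{\delta(I_2)}$. Apply Corollary 5. ∎

### Proof of (e)

We prove the following statement for every $\chi\in W\varpi$. All ring maps are local $K$-algebra maps.

> $P(\chi)$: There is a frame $\xi_\chi$ of a licci ideal in some $S=K[Y]_{(Y)}$, with class in $x_\chi$ and with the following property. After any padding, every frame $\xi$ over a local $K$-algebra $R$ with $[\xi]\in B^-x_\chi$ has the form $\beta\,\varphi(\xi_\chi)$, for some $\beta\in B^-(R)$ and some specialization $\varphi:S\to R$.

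Here classes over $R$ are taken with $k=R/\mathfrak m$. By Lemma 6, $[\varphi(\xi_\chi)]\in x_\chi$. For sorted $\chi$, the ideal of $\xi_\chi$ is the required $I_\chi$.

*$P(\varpi)$ holds.* Take $S=K$ and $\xi_\varpi=(1,0,\dots,0;0)$. If $[\xi]\in B^-x_\varpi$, then $f_1$ is a unit and $e=0$. Take a lower triangular $\beta$ with first column $f$.

*$P(\chi)$ implies $P(\theta\chi)$.* Replacing $\xi_\chi$ by $\tilde\xi_\chi$, which specializes to it, we may assume that $\xi_\chi$ is regular. By (4), it has a link $\xi_{\theta\chi}$ with class in $x_{\theta\chi}$.

Let $[\xi]\in B^-x_{\theta\chi}$. It suffices to treat $\tilde\xi$ and then specialize, so assume that $\xi$ is regular. By (6) and $P(\chi)$, we can write $\xi^*=\beta\,\varphi(\xi_\chi)$. As $\beta$ is lower triangular, $\varphi(\xi_\chi)$ is regular, and $\varphi(\xi_{\theta\chi})$ is a link of it. Linking back gives $\xi\in B^-(R)\,\varphi(\xi_{\theta\chi})$.

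*Induction on $\ell(\chi)$.* Let $\chi\ne\varpi$, and choose $v$ with $\chi_v<0$. By the previous step we may replace $\chi$ by $\theta\chi$. So assume that $v=(i,i+1)\in S_{c+n}$. By induction, $P(v\chi)$ holds.

Let $E(r)$ be the elementary substitution $f_{i+1}\mapsto f_{i+1}+rf_i$. Adjoin one new variable $Y_0$, with $\varepsilon(Y_0)=0$, and put
$$
\xi_\chi=v\,E(Y_0)\,\xi_{v\chi}.
$$
Its class lies in $x_\chi$.

Let $[\xi]\in B^-x_\chi$. After acting by $B^-(R)$, we may assume that $[\xi]\in x_\chi$. Then $v\xi=\beta\,\varphi(\xi_{v\chi})$, and $\varepsilon(\beta)$ stabilizes $x_{v\chi}$. Since $(v\chi)_v>0$, Corollary 5 shows that $\beta_{i+1,i}\in\mathfrak m$.

Hence $\beta=\beta'E(r)$ with $r\in\mathfrak m$, $\beta'\in B^-(R)$ and $\beta'_{i+1,i}=0$. The last condition gives $v\beta'v\in B^-(R)$. Extend $\varphi$ by $Y_0\mapsto r$. Then $\xi=(v\beta'v)\,\varphi(\xi_\chi)$, as required. ∎

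### Proof of the corollary

The first assertion is (d) and (e). A common deformation of two licci ideals in power series rings is a Cohen–Macaulay ideal in a regular ring. It is therefore perfect, and (d) applies.

Conversely, let $I_i\subset R_i=K[[X_i]]$, for $i=1,2$, have the same decoration $\chi$. Let $\varphi_i$ be the specializations given by (e). Put $P=K[[Y,X_1,X_2]]$ and $J=I_\chi P$.

Dividing by the regular sequence $Y-\varphi_1(Y),\,X_2$ turns $(P,J)$ into $(R_1,I_1)$. By (F1), $\operatorname{Tor}_1^P(P/J,R_1)=0$, so this sequence is also regular on $P/J$. The same holds for $I_2$. Thus $J$ is a common deformation. The statement about the graph now follows from (c) and (e). ∎

If one requires the common deformation to be rigid, it suffices to replace $J$ by a rigid deformation of it, which exists by [B, He].

## 8. Agreement with the earlier labelling

The properties in the theorem determine $\delta$. Let $\delta'$ be another assignment that satisfies (a) and (b), sends $R$ to $((1),\varnothing)$, and separates exactly the same pairs of ideals as $\delta$. We show that agreement on an ideal $I$ implies agreement on all its links.

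For $0\ne h\in I/\mathfrak mI$, let $\lambda(h)$ be the largest $\lambda_i$ such that $h_i$ occurs in $h$. By (b), the decoration of a link by $a\equiv(h,0,\dots,0)$ determines $\lambda(h)$ and is determined by it. So the function $\lambda(h)$ has the same level sets for $\delta$ and $\delta'$.

The spans of these level sets form a flag in $I/\mathfrak mI$, which is therefore the same for both assignments. The parts selected in (b) depend only on the position of the span of $a$ relative to this flag. So $\delta$ and $\delta'$ agree on all links of $I$, and by induction on all licci ideals.

For $c=3$ in characteristic zero, the labelling of [GNW2] has these properties, by Theorem 2.1 and Remarks 3.5 and 3.6 there. It therefore equals ours.
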